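\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\TT{\mathbb T}
\def\cU{\mathcal U}\def\cV{\mathcal V}\def\cX{\mathcal X}\def\cO{\mathcal O}
\def\diff{\operatorname{Diff}^1_\omega(M)}
\def\id{\operatorname{id}}\def\dv{\operatorname{div}}
\def\diam{\operatorname{diam}}\def\inte{\operatorname{int}}
\def\eps{\varepsilon}\def\sg{\mathsf g}\def\sfb{\mathsf b}
\newcommand{\sz}[1]{\langle #1\rangle}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{ques}{Question}
\newtheorem{prob}{Problem}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\title{Periodicity and genericity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a $C^1$ closing lemma for almost all orbits at once: a conservative diffeomorphism of a compact connected manifold is a $C^1$-limit of conservative diffeomorphisms whose periodic points have full measure if and only if it has no dominated splitting. This answers a question of Avila, Crovisier and Wilkinson. We then obtain a $C^1$ version of Lax's cyclic approximation theorem and apply it to generic diffeomorphisms. For instance, a $C^1$-generic area-preserving surface diffeomorphism is either Anosov, or rigid and of rank one.
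\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Periodic approximation of conservative systems}
\subsubsection{Measurable maps and homeomorphisms}

Much of what is known about typical measure-preserving systems comes from comparing them with periodic ones. In the measurable category this method goes back to Halmos and Rokhlin (see \cite{Ha}). For conservative homeomorphisms it starts with Oxtoby and Ulam \cite{OU}, who proved that ergodicity is generic. Lax \cite{La} showed, with the marriage lemma, that such a homeomorphism is uniformly close to a permutation of small cubes, and this permutation can be made cyclic. Approximations of this kind describe the generic homeomorphism far beyond ergodicity. It has simple singular spectrum and is not mixing (Katok and Stepin \cite{KS}), and it shares all the generic properties of abstract transformations (Alpern \cite{Al}).

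These constructions move each cube independently of its neighbours, by a distance at least comparable to its size. Such a move is not small in the $C^1$ topology. In high regularity, KAM theory shows that the conclusions themselves are false.

\subsubsection{Conservative $C^1$ dynamics}

In the $C^1$ topology one can close an orbit (Pugh and Robinson \cite{PR}), and even do so while shadowing it (Ma\~n\'e \cite{Ma}). Bonatti and Crovisier \cite{BC} proved a connecting lemma for pseudo-orbits and deduced that generic conservative diffeomorphisms are transitive. Combining it with \cite{BDP}, they showed that in the absence of a dominated splitting one can create a periodic orbit whose derivative at the period is the identity. They also asked how Lebesgue almost every orbit of a generic diffeomorphism behaves.

Following work of Ma\~n\'e, Bochi \cite{Bo1} and Bochi--Viana \cite{BV}, Avila, Crovisier and Wilkinson \cite[Theorem B]{ACW} obtained a dichotomy. A generic conservative diffeomorphism
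\begin{itemize}
\item either has a dominated splitting, and is ergodic and non-uniformly hyperbolic,
\item or has all its Lyapunov exponents equal to zero almost everywhere.
\end{itemize}
On every surface other than the torus, only the second case occurs. The same authors asked whether periodic approximation is available in that case.

\begin{ques}[{\cite[Question 2]{ACW}}]
Is every conservative $C^1$ diffeomorphism of zero metric entropy a $C^1$-limit of diffeomorphisms whose periodic points have full measure?
\end{ques}

As they observe, \cite{BDP,BC,Av} give a dense set of periodic balls. These balls are created one at a time, and there is no lower bound for the measure they occupy.

\subsection{Precise statement of the results}
\subsubsection{The closing lemma for almost every orbit}

Throughout, $M$ is a compact connected manifold without boundary, of dimension $d\geq2$. It carries a Riemannian metric and a smooth volume form $\omega$, which defines a probability measure $m$. A map is \emph{conservative} if it preserves $\omega$, and $\diff$ is the space of conservative $C^1$ diffeomorphisms with the $C^1$ topology. \emph{Smooth} means $C^\infty$.

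An \emph{$\ell$-dominated splitting} over an invariant set is a decomposition of the tangent bundle into two non-zero invariant subbundles $E,F$ of constant dimensions, such that $|Df^\ell u|\le\frac12|Df^\ell v|$ for all unit vectors $u\in E_x$, $v\in F_x$. We call $f$ \emph{dominated} if $M$ has such a splitting for some $\ell$. This is an open condition, and for fixed $\ell$ these splittings pass to limits of maps and of orbits \cite{BDP}.

\begin{theo}\label{t.main}
For $f\in\diff$ the following are equivalent:
\begin{enumerate}
\item $f$ is not dominated;
\item every neighbourhood of $f$ in $\diff$ contains a diffeomorphism having an open set of full measure that consists of periodic points.
\end{enumerate}
\end{theo}

A dominated diffeomorphism has positive metric entropy \cite[Corollary 1]{ACW}. The answer to the question above is therefore positive.

\subsubsection{Cyclic approximation}

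A \emph{periodic tower} of a smooth diffeomorphism $g$ is a disjoint union $D\cup g(D)\cup\dots\cup g^{q-1}(D)$, where $D$ is a closed cube in some smooth conservative chart and $g^q=\id$ near $D$. The sets $g^t(D)$ are its \emph{levels}. Here is the $C^1$ version of Lax's theorem.

\begin{theo}\label{t.cyclic}
Suppose that $f\in\diff$ is not dominated, and let $\delta>0$. Every neighbourhood of $f$ contains a smooth diffeomorphism having a single periodic tower of measure larger than $1-\delta$, all of whose levels have diameter less than $\delta$.
\end{theo}

\subsubsection{Consequences for generic diffeomorphisms}

A transformation has \emph{rank one} if there is a sequence of Rokhlin towers such that every measurable set is a limit in measure of unions of their levels. It is \emph{rigid} if $f^{q_j}\to\id$ in measure for some sequence $q_j\to\infty$.

\begin{coro}\label{c.generic}
There is a residual subset of $\diff$ whose non-dominated elements are rigid and of rank one. In particular they have simple singular spectrum and are not mixing.
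\end{coro}

This contrasts with topological mixing, which is generic \cite{BC}. On a surface, the dominated conservative diffeomorphisms are the Anosov ones, which gives the statement in the abstract. If $TM$ has no non-trivial splitting, as on even-dimensional spheres, no diffeomorphism is dominated. Since rank one implies ergodicity, the corollary and \cite[Theorem B]{ACW} also contain a positive answer to \cite[Probl\`eme 2]{BC}.

\subsection{Open problems}

\begin{prob}
Can the diffeomorphism in Theorem~\ref{t.main} be chosen smooth? \emph{Our construction gives a smooth map only if a set of small measure is left out.}
\end{prob}
\begin{prob}
Do Theorems~\ref{t.main} and~\ref{t.cyclic} hold for symplectic perturbations in dimension $\geq4$?
\end{prob}
\begin{prob}
Is every generic isomorphism-invariant property of abstract transformations also generic among non-dominated diffeomorphisms, as in \cite{Al}?
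\end{prob}

\subsection{Presentation of the article}
\subsubsection{Idea of the proof of Theorem~\ref{t.main}}

One would like to make $f$ affine on the small cubes of a high tower, and then rearrange these cubes into cycles. The difficulty is that a small proportion of the cubes is lost at each passage through the tower, whereas the cycles are extremely long. We deal with this in three steps.

First we show that, when the exponents vanish, a perturbation spread over time $\tau$ can change the derivative by any prescribed matrix of distortion at most $e^{c\tau}$, on a proportion $1-p$ of a cube. It is essential that $c$ does not depend on $p$. The elementary perturbations are the laminates of convex integration \cite{MS}. They are nested at finer and finer scales so that they behave like independent random variables, an idea of Bochi \cite{Bo2} also used in \cite{ACW}.

Next we recover the lost cubes. An orbit whose derivative has gone wrong is corrected during its later passages through the tower, the most recent error being treated first. This is a last-in first-out queue, and the first step gives it a negative drift. The result is an auxiliary return map which is piecewise affine, has a constant \emph{hyperbolic} derivative, and has pieces of log-integrable size.

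Finally we use this hyperbolicity to close orbits. At scale $2^{-2N}$, the proportion of cubes lost at each step is now $o(1/N)$. As in Hopf's argument and Katok's closing lemma \cite{Ka}, the past of a typical point can be joined to the future of a nearby one in time $O(N)$. Linear programming duality, which takes the place of Lax's marriage lemma, then shows that most cubes can be arranged in cycles. Only finitely many of the corrections are used by these cycles, so the resulting map is smooth.

\subsubsection{Organization of the article}

Section~\ref{s.tools} presents the elementary perturbations and states the main step, Proposition~\ref{p.main}. Sections~\ref{s.steer}, \ref{s.affine} and~\ref{s.close} carry out the three steps above. Theorem~\ref{t.main} is deduced in Section~\ref{s.full}. In Section~\ref{s.cyclic} we join the towers into one, using the perturbation boxes of \cite{BC}, and prove Theorem~\ref{t.cyclic} and Corollary~\ref{c.generic}. The appendix proves a pasting lemma.

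Sections~\ref{ss.relative} and~\ref{ss.connect} use perturbations from \cite{BV,BC,Ro} together with information on their supports that comes from their proofs. We state there exactly what is used. Proposition~\ref{p.main} does not depend on it.

\section{Elementary perturbations and statement of the main step}\label{s.tools}

Unless otherwise stated, the perturbations we construct are smooth and conservative. A compactly supported diffeomorphism $k$ of $\RR^d$ is \emph{$\eps$-small} if $\|Dk-I\|\le\eps$. A \emph{box} is a product of intervals. Its \emph{$\theta$-core} is the concentric homothetic closed box of relative volume $1-\theta$. For an invertible matrix $P$ we put
$$\sz P=\log\max(\|P\|,\|P^{-1}\|),$$
so that $\sz{PP'}\le\sz P+\sz{P'}$.

\begin{lemm}[Pasting]\label{l.paste}
Let $Q_0\subset\inte Q_1$ be concentric closed cubes. There are $\eta_0,C>0$ and a compact set $Q''\subset\inte Q_1$ with the following property. If $\psi\colon Q_1\to\RR^d$ is smooth and conservative and $\eta=\|\psi-\id\|_{C^1}\le\eta_0$, there is a smooth conservative diffeomorphism $k$ supported in $Q''$, equal to $\psi$ near $Q_0$, such that
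$$\|k-\id\|_{C^1}\le C\eta,\qquad \|D^2k(x)\|\le C/d(x,Q_0)\quad(x\notin Q_0).$$
\end{lemm}

To \emph{paste} $\psi$ on a cube means to apply this lemma after rescaling the cube to unit size.

\begin{lemm}\label{l.move}
Let $(K_i)$ and $(K'_i)$ be two finite families of pairwise disjoint closed boxes in an open box $U$, and let $a_i\colon K_i\to K_i'$ be affine bijections of determinant $1$. For every $\eps>0$, some finite product of $\eps$-small maps supported in $U$ coincides with $a_i$ near $K_i$ for all $i$.
\end{lemm}
\begin{proof}
By the disc theorem, the $a_i$ extend to the end point of a compactly supported isotopy of $U$. Since $U\setminus\bigcup K_i$ is connected, Moser's theorem \cite{Mo} makes this end point conservative without changing it near the $K_i$. Its version with parameters then makes the whole isotopy conservative. Cut the isotopy into short pieces.
\end{proof}

\begin{prop}\label{p.main}
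Let $f\in\diff$, and let $X$ be a non-empty invariant open set, almost every point of which is non-periodic and has only zero Lyapunov exponents. For every neighbourhood $\cU$ of $f$ and every $\delta>0$, there is a neighbourhood $\cV$ of $f$ with the following property.

Every smooth $f'\in\cV$ that preserves $X$ can be modified, on a compact subset of $X$, into a smooth $g\in\cU$ having finitely many disjoint periodic towers in $X$ of total measure larger than $(1-3\delta)m(X)$.
\end{prop}

The data $f,X,\cU,\delta$ are fixed until the end of Section~\ref{s.close}, and we rescale $\omega$ so that $m(X)=1$. Choose finitely many disjoint open sets, each relatively compact in a smooth conservative chart, whose union $M_0$ has full measure. Placing their images far apart, we regard $M_0$ as an open subset of $\RR^d$. Derivatives are computed in these coordinates.

Shrinking $\cU$, we may assume $\|Dg^{\pm1}\|\le K$ for $g\in\cU$. We fix $\eps\in(0,1/10)$ such that $f'\circ k\in\cU$ whenever $f'$ is close enough to $f$ and $k$ is $10\eps$-small, is supported in $M_0$ and moves points by less than $\eps$. The last condition will always hold because our cubes are small.

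For a point $x$ whose orbit stays in $M_0$, write $A_t=Df(f^tx)$ and $A^t=Df^t(x)$.

\begin{defi}
A map $h$ supported in an open set $V\subset\RR^d$ is \emph{$(x,\tau)$-admissible} if $h=k_{\tau-1}\circ\dots\circ k_0$, where each $k_t$ is compactly supported in $V$ and $\|A^tDk_t(A^t)^{-1}-I\|\le\eps$.
\end{defi}

This property is preserved by translations, by homotheties and by finite disjoint unions.

\begin{rema}\label{r.insert}
Suppose that $V,\dots,f'^{\tau-1}(V)$ are disjoint subsets of $M_0$ and that $\|Df'^t(y)(A^t)^{-1}-I\|\le\eps/10$ for $y\in V$ and $t\le\tau$. Then the maps $f'^tk_tf'^{-t}$ are $2\eps$-small and have disjoint supports. Composing $f'$ with them replaces $f'^\tau$ by $f'^\tau\circ h$ on $V$ and preserves the sets $f'^t(V)$. We say that we \emph{insert} $h$.
\end{rema}

\section{Prescribing the derivative on most of a cube}\label{s.steer}
\subsection{Statement of the result}

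\begin{prop}\label{p.steer}
There is $c>0$, depending only on $d$ and $\eps$, with the following property. For every $p>0$ and almost every $x\in X$ there is $\tau_0(x,p)$, measurable in $x$, such that for $\tau\ge\tau_0(x,p)$:

$(*)$ for every $P\in SL(d,\RR)$ with $\sz P\le c\tau$, there are an $(x,\tau)$-admissible map $h$ supported in $(0,1)^d$ and finitely many disjoint closed cubes in $(0,1)^d$, of total volume larger than $1-p$, on each of which $h(y)=Py+b$ for some dyadic vector $b$.
\end{prop}

In this section $x$ is fixed and $\tau\to\infty$. Since the exponents vanish,
\begin{equation}\label{e.subexp}
\max_{0\le t\le t'\le\tau}\sz{A^{t'}(A^t)^{-1}}=o(\tau).
\end{equation}
All the terms $o(\tau)$ below are uniform in the choices made.

\subsection{A game of matrices}

A \emph{move} consists in choosing a time $t\in[0,\tau)$ not used before, a number $\lambda\in[0,1]$, and a matrix $N$ of rank at most one with $N^2=0$ and $\|N\|\le\eps/2$. The matrix $A_t$ is then replaced by
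$$A_t(I+(1-\lambda)N)\ \text{ with probability }\lambda,\qquad A_t(I-\lambda N)\ \text{ with probability }1-\lambda.$$
In particular we have the \emph{fair moves}, with equiprobable outcomes $A_t(I\pm N)$, where $\|N\|\le\eps_1:=\eps/4$. A \emph{strategy} is a finite tree of moves, each chosen according to the previous outcomes. The times need not be used in increasing order. The \emph{product} of a strategy is the product of the modified matrices, in chronological order.

\begin{lemm}\label{l.game}
If the product of some strategy equals $A^\tau P$ with probability larger than $1-p$, then the conclusion of $(*)$ holds for $P$.
\end{lemm}
\begin{proof}
Consider one move with $N\ne0$, and a bounded open set $V$. Choose linear coordinates in which $\tilde N=(A^t)^{-1}NA^t$ is $e_2e_1^T$. Let $\Psi$ be a smooth periodic function with $-\lambda\le\Psi''\le1-\lambda$, such that $\Psi''$ equals $1-\lambda$ and $-\lambda$ on intervals that fill proportions of a period close to $\lambda$ and $1-\lambda$. Let $\chi\colon V\to[0,1]$ be smooth, compactly supported, and equal to $1$ on an open set filling most of $V$. Put $G(y)=j^{-2}\chi(y)\Psi(jy_1)$.

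The field $(-\partial_2G,\partial_1G,0,\dots,0)$ is divergence free, and its derivative is $\chi\Psi''(jy_1)\tilde N+O(1/j)$. As $\tilde N^2=0$, its time-one map $k$ satisfies
$$Dk=I+a\tilde N+O(1/j),\qquad a=a(y)\in[-\lambda,1-\lambda].$$
For large $j$ this gives $\|A^tDk(A^t)^{-1}-I\|<\eps$. Along trajectories on which $\chi\equiv1$, we have $k(y)=y+j^{-1}\Psi'(jy_1)e_2$. Hence $Dk$ equals exactly $I+(1-\lambda)\tilde N$, or exactly $I-\lambda\tilde N$, on open subsets of $V$ of relative volumes as close as we wish to $\lambda$ and $1-\lambda$.

We now follow the tree. To each node we attach open sets $V_0,\dots,V_\tau$ with $k_t(V_t)=V_{t+1}$, such that on $V_t$ the map $k_t$ is the identity if $t$ is unused, and has the constant derivative prescribed by the outcome otherwise. At the root, all $V_t$ equal $(0,1)^d$. To play a move at time $t$, redefine $k_t$ inside $V_t$ as above. This preserves all the sets of the node. Transporting the two open subsets of $V_t$ forwards and backwards gives the sets of the two children. They are disjoint at every time, so distinct branches do not interfere.

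We obtain an admissible $h$ with $Dh=P$ on an open set of volume larger than $1-p$. Choose the cubes inside this set. Composing $k_0$ with a map that is an arbitrarily small translation on each cube makes the vectors $b$ dyadic.
\end{proof}

\subsection{Two elementary strategies}

A \emph{flag} is a line together with a hyperplane containing it.

\begin{lemm}[Aiming]\label{l.aim}
For almost every $x\in X$ and all $\theta,p'>0$, the following holds for large $\tau$. Given two flags and an interval of $[0,\tau)$ of length at least $\theta\tau$, there is a strategy on this interval whose product $J$ satisfies $\sz J=o(\tau)$ and sends the first flag to the second with probability larger than $1-p'$.
\end{lemm}
\begin{proof}
We start with a variant of the argument used in \cite{BV} to exchange directions. Put $\alpha=\eps_1/2$. One outcome of a fair move can send a given line to any line within angle $\alpha$.

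Consider $n$ consecutive times, numbered from $0$, and two non-zero vectors with unperturbed iterates $u_t,w_t$. If the lines $\RR u_t$ and $\RR w_t$ make an angle less than $\alpha$ for some $t<n$, one move can pass from the first to the second. Otherwise the line spanned by $u_t+e^rw_t$ turns, as $r$ varies, with speed at most $1/(2-2\cos\alpha)$. So one move can increase $r$ by $\gamma_1=\alpha(2-2\cos\alpha)$. At time $0$ we pass from $\RR u_0$ to the line with $e^r|w_0|=\frac\alpha2|u_0|$. We then increase $r$ at each step. At time $n-1$ we can pass to $\RR w_{n-1}$, provided that $|u_{n-1}|\le\frac\alpha2e^r|w_{n-1}|$. This holds if $n$ is larger than some $n_0(\eps,K)$ and the unperturbed product $B$ over these times satisfies $\sz B\le\gamma_1n/4$. Call such a segment \emph{good}. On a good segment, any line can thus be sent to any other with probability at least $2^{-n}$.

For almost every $x$ there is $n>n_0$ such that the segment $[0,n)$ is good. By the ergodic theorem for $f^n$, the segments $[jn,(j+1)n)$ are then almost surely good with positive frequency. So the number of disjoint good segments in our interval tends to infinity with $\tau$. In each of them we try to reach the unperturbed preimage of the target line, and we stop at the first success. A number of trials independent of $\tau$ makes the probability of failure less than $p'/2$.

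The current hyperplane and the preimage of the target hyperplane now both contain the current line. We repeat the argument, on later good segments, for their normal vectors and the inverse transposed matrices. These vectors stay orthogonal to the current line. The move that changes $\nu$ into $\nu\pm\nu'$, with $\nu'\perp\nu$, is given by $N=-\nu\nu'^T/|\nu|^2$. Both outcomes fix the current line, because it is orthogonal to $\nu'$.

The number of moves is bounded independently of $\tau$, so \eqref{e.subexp} gives $\sz J=o(\tau)$.
\end{proof}

\begin{lemm}[Stretching]\label{l.stretch}
There is $\gamma=\gamma(\eps)>0$ with the following property. On any interval of $[0,\tau)$ of length $\tau_1$ there is a strategy whose product always has singular values $s_1\ge\dots\ge s_d$ satisfying
$$s_1=e^{b+o(\tau)},\qquad s_2\le e^{o(\tau)},\qquad s_d\le e^{-b+o(\tau)},\qquad\text{where }b=\gamma\tau_1.$$
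\end{lemm}
\begin{proof}
Let $\Pi_t$ be the iterates of a $2$-plane, and let $B_t\colon\Pi_t\to\Pi_{t+1}$ be the restriction of $A_t$, multiplied by the scalar that makes it area preserving. Put $\Lambda_0=8/\eps_1$. By backward induction, starting from the usual norm, we construct Euclidean norms $|\cdot|_t$ on $\Pi_t$ that define the usual area, are within a factor $\Lambda_0$ of the usual norm, and have the following property: for each $u\in\Pi_t$, some fair move inside $\Pi_t$ satisfies
$$|B_t(I\pm N)u|_{t+1}\ge e^\gamma|u|_t\quad\text{for both signs.}$$

In a suitable orthonormal basis, $|B_tv|_{t+1}^2=\Lambda^2v_1^2+\Lambda^{-2}v_2^2$ with $\Lambda\ge1$.
\begin{itemize}
\item If $\Lambda\le\Lambda_0$, put $|v|_t=|B_tv|_{t+1}$. Let $u^\perp$ be $u$ rotated by a right angle for this norm, and set $Nu=\eps_1\Lambda_0^{-2}u^\perp$, $Nu^\perp=0$. Then $\|N\|\le\eps_1$, and the gain is $e^\gamma:=(1+\eps_1^2\Lambda_0^{-4})^{1/2}$.
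\item If $\Lambda>\Lambda_0$, let $|\cdot|_t$ be the usual norm. Take $N=0$ if $|u_1|\ge\eps_1|u|/4$, and $N=\eps_1e_1e_2^T$ otherwise. In both cases the first coordinate of $(I\pm N)u$ has modulus at least $\eps_1|u|/4$, so the gain is at least $2$.
\end{itemize}

Extend each $N$ by zero on $\Pi_t^\perp$. Follow a vector $u_t\in\Pi_t$, play these moves until the accumulated gain reaches $e^b$, and then stop. The modified matrices respect $\RR u_t\subset\Pi_t\subset\RR^d$, so they are block triangular in orthonormal frames. Over any subinterval, \eqref{e.subexp} gives the following bounds for the three diagonal blocks. The first lies between $e^{-o(\tau)}$ and $e^{b+o(\tau)}$. The second is at most $e^{o(\tau)}$, because areas in $\Pi_t$ are unchanged. The third is unperturbed, so its norm is at most $e^{o(\tau)}$.

Each block of the full product is a sum of at most $\tau^2$ terms. Each term contains at most one product of each kind of diagonal block, and at most two bounded off-diagonal factors. Hence $s_1\le e^{b+o(\tau)}$, and the map induced modulo $\RR u_t$ has norm at most $e^{o(\tau)}$, which bounds $s_2$. Finally the vector we follow is stretched by $e^{b+o(\tau)}$, while areas in the plane change by $e^{o(\tau)}$. This gives the lower bound for $s_1$ and the upper bound for $s_d$.
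\end{proof}

\subsection{Proof of Proposition~\ref{p.steer}}

A tiny shear placed between an expansion and the matching contraction becomes a huge shear, as in Ma\~n\'e's perturbations along periodic orbits \cite{Ma}. A tiny shear can be obtained with probability close to one.

By Gaussian elimination with pivoting, there are $r$, $C_d$ and a fixed list $N_1,\dots,N_r$ of matrices $e_ie_j^T$, $i\ne j$, all depending only on $d$, such that every $G\in SL(d,\RR)$ can be written
\begin{equation}\label{e.gauss}
G=(I+x_rN_r)\cdots(I+x_1N_1),\qquad|x_i|\le e^{C_d(1+\sz G)}.
\end{equation}
(The list can be fixed because some $x_i$ may be zero.) Put $c=\gamma/(5rC_d)$, $\tau_1=\lfloor\tau/4r\rfloor$ and $b=\gamma\tau_1$. Take $4r$ consecutive intervals of length $\tau_1$, starting at $0$, and arrange them in $r$ groups of four. The products over the intervals of group $i$ will be denoted, chronologically, by $J_i,S_i,J'_i,S'_i$. We play in four rounds.

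\medskip\noindent\emph{First round.} Obtain all the $S_i$ and $S_i'$ from Lemma~\ref{l.stretch}. Dropping the index $i$ from the vectors, write $S_iv_j=s_jw_j$ with $(v_j),(w_j)$ orthonormal. Let $(v'_j)$ be the corresponding basis in the source of $S_i'$, with singular values $s'_j$.

\medskip\noindent\emph{Second round.} Leaving the first time of its interval unused, aim $J'_i$ so that it sends $(\RR w_1,w_d^\perp)$ to $(\RR v'_d,v_1'^\perp)$. Up to a factor $\|J'_i\|$, the norm of $S'_iJ'_iS_iv_j$ is then at most $s_1s'_d$ for $j=1$, at most $s_2s'_2$ for $1<j<d$, and at most $s_ds'_1$ for $j=d$. The determinant is $1$, so $\sz{S'_iJ'_iS_i}=o(\tau)$.

\medskip\noindent\emph{Third round.} Let $T_i$ be the product from time $0$ to the end of the interval of $J_i$. For $i=1,\dots,r$ in turn, aim $J_i$ so that $T_i$ sends $(\operatorname{im}N_i,\ker N_i)$ to $(\RR v_d,v_1^\perp)$. Since $\sz{T_i}=o(\tau)$, we have
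$$T_i^{-1}v_dv_1^TT_i=\mu_iN_i,\qquad|\mu_i|=e^{o(\tau)}.$$
The product $S$ over $[0,\tau)$ at this stage satisfies $\sz S=o(\tau)$. Write $G=S^{-1}A^\tau P$ as in \eqref{e.gauss}. By the choice of $c$, we have $|x_i|\le e^b$ for large $\tau$.

\medskip\noindent\emph{Fourth round.} We have
$$(I+\xi w_dw_1^T)S_iT_i=S_iT_i\big(I+\xi\mu_i(s_1/s_d)N_i\big).$$
Define $\xi_i$ by $\xi_i\mu_is_1/s_d=x_i$. Then $|\xi_i|\le e^{-b+o(\tau)}$. At the unused time that follows $S_i$, play the move with $N=\pm\frac\eps2w_dw_1^T$ and $1-\lambda=2|\xi_i|/\eps$. It inserts $I+\xi_iw_dw_1^T$ with probability $1-o(1)$. If these $r$ moves succeed, the product is $SG=A^\tau P$.

\medskip
With $p'=p/(4r)$ in Lemma~\ref{l.aim}, the total probability of failure is less than $p$ for large $\tau$. Lemma~\ref{l.game} concludes the proof. The threshold $\tau_0$ is measurable, since it is determined by \eqref{e.subexp} and by the positions of the good segments.\qed

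\section{Existence of a piecewise affine return map}\label{s.affine}

Let $\Delta=\operatorname{diag}(2^{d-1},\frac12,\dots,\frac12)$. Divide a dyadic cube into equal cubes, $2^{d-1}$ times smaller, called its \emph{bricks}. The same cube is tiled by equally many translates of $\Delta(\text{brick})$, called its \emph{plates}. By Lemma~\ref{l.move} there is $L=L(d,\eps,\delta)$ such that every bijection from plates to bricks is realized on their $\delta$-cores, with derivative $\Delta^{-1}$, by a product of $L$ maps that are $\eps$-small and supported in the open cube.

There is $C_0=C_0(K)\geq\log K$ such that $\sz{Dh}\le C_0\tau$ whenever $h$ is an $(x,\tau)$-admissible map composed with an $\eps$-small one. Indeed, for an admissible $h$, the matrix $A^\tau Dh$ is a product of $\tau$ matrices whose norms, and those of their inverses, are at most $2K$.

We now choose $p$ so small that, with $\beta=(4L+11)p$,
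\begin{equation}\label{e.p}
\tfrac34(1-2p)c-4pC_0\ge\tfrac c2,\qquad\big(3+2C_0(L+2)/c\big)\beta<\delta.
\end{equation}
Then we take $\tau$ large, and put $\sigma=c\tau$ and $H=(L+2)\tau$.

\subsection{A first tower}

\begin{lemm}\label{l.tower}
If $\tau$ is large and $f'$ is smooth, preserves $X$ and is close enough to $f$, there are a perturbation $g_1$ of $f'$ and a finite union $W\subset X$ of disjoint open cubes with the following properties. Let $F$ be the first return map of $g_1$ to $W$, and $R$ the return time.
\begin{enumerate}
\item We have $R\ge H$. The open set $W_g=\{R=H\}$ satisfies $Hm(W_g)>1-\beta$. On it, $F$ is locally $y\mapsto\Delta y+b$, with $b$ in a finite set of dyadic vectors.
\item Each cube of $W$ has a \emph{reference point} $x$ satisfying $(*)$, such that the following holds. Let $k$ be a product of $L$ maps that are $\eps$-small, let $k'$ be $\eps$-small, and let $h'$ be $(x,\tau)$-admissible on each cube, all being supported in $W$. Then $F\circ h'\circ k'\circ k$ is the first return map to $W$ of a smooth $g\in\cU$. This $g$ equals $f'$ outside a compact subset of $X$, and its return times are at least $H$.
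\end{enumerate}
\end{lemm}
\begin{proof}
Let $Y$ be the set of $x\in X$ such that each of the points $z=f^{j\tau}x$, $0\le j\le L+1$, satisfies $\tau_0(z,p)\le\tau$ and $\sz{Df^\tau(z)}\le\sigma/4$. For large $\tau$ we have $m(Y)>1-p$.

Take every $H$-th level of a very high Rokhlin tower. This gives a set $E$ such that $E,\dots,f^{H-1}E$ are disjoint and $Hm(E\cap f^{-H}E)>1-2p$. Replacing $E$ by one of these iterates, we may assume $Hm(E\setminus Y)\le p$. Approximate $E\cap Y$ by a compact subset that avoids the dyadic hyperplanes. Let $V$ be the union of the open dyadic cubes of a very high generation that meet this subset, and mark a point of the subset in each of them.

For $f'$ close to $f$, the sets $f'^t(\overline V)$, $0\le t<H$, are disjoint and lie in $X\cap M_0$, and $Hm(V\cap f'^HV)>1-5p$. Moreover, if $x$ is the marked point of a cube, Remark~\ref{r.insert} applies to the image of this cube under $f'^{j\tau}$, with the point $f^{j\tau}x$.

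Fix $j\in\{0,\dots,L-1,L+1\}$. Put $\chi=\id$ if $j<L$, and $\chi=\Delta\circ f'^{-\tau}$ if $j=L+1$. Fill most of $f'^{j\tau}(V)$ with finitely many disjoint tiny cubes. On each of them let $P$ be the value of $(Df'^\tau)^{-1}D\chi$ at the centre. Then $\sz P\le\sigma$, and we insert a rescaled copy of the map $h$ given by $(*)$. On each cube where $h$ coincides with an affine map $\bar h$, the derivative of $f'^\tau\circ\bar h$ is as close as we wish to $D\chi$. So, for a suitable dyadic $b$, we can paste $(f'^\tau\circ\bar h)^{-1}\circ(\chi+b)$ on that cube by an $\eps$-small map. After this, the $\tau$-th iterate is locally $\chi$ plus a dyadic vector, on an open subset of $f'^{j\tau}(V)$ of relative measure larger than $1-2p$.

These $L+1$ operations define $g_1$. Let $W$ be a finite union of disjoint open cubes of points of $V$ for which all of them succeed, with $Hm(V\setminus W)\le(2L+3)p$. On each of these cubes, $g_1^{j\tau}$ is a translation for $j\le L$, and $g_1^H$ is $y\mapsto\Delta y+b$. Since $g_1^H(V)=f'^H(V)$,
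$$Hm(W_g)>1-5p-2(2L+3)p=1-\beta.$$

For item 2, place the factors of $k$ at the times $0,\tau,\dots,(L-1)\tau$, conjugating them by these translations. Place $k'$ at time $L\tau$, and insert $h'$ in the unused interval $[L\tau,(L+1)\tau)$. The reference point is the image of the marked point under $f^{L\tau}$. At each level $f'$ has been composed with at most three $2\eps$-small maps, so $g\in\cU$.
\end{proof}

Let $W_b$ be the open set of points of $W$ whose first return to $\overline W$ occurs after time $H$ and lies in $W$. Then $W_g\cup W_b$ has full measure in $W$, and Kac's formula gives
\begin{equation}\label{e.bad}
\int_{W_b}R\,dm\le\beta,\qquad m(W_b)\le\beta/H.
\end{equation}
From now on, constants denoted by $C$ may depend on everything chosen so far.

\subsection{The correction performed at one passage}\label{ss.station}

Let $\varphi$ be a smooth conservative diffeomorphism between open subsets of $W$. Let $\rho(\varphi,z)$ be the largest $\rho\le1$ such that the ball $B(\varphi z,\rho)$ lies in the image of $\varphi$ and
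$$\|D\varphi(z)\,D^2(\varphi^{-1})\|\le1/\rho\quad\text{on this ball.}$$
Put $\kappa(\varphi,z)=-\log\rho(\varphi,z)$. For a composition, with $y=\varphi_1z$, we have
\begin{equation}\label{e.comp}
\kappa(\varphi_2\varphi_1,z)\le\max\big(\kappa(\varphi_1,z),\kappa(\varphi_2,y)\big)+3\sz{D\varphi_2(y)}+2.
\end{equation}
Indeed, let $P=D\varphi_2(y)$, $\Lambda=e^{\sz P}$, $\psi_1=D\varphi_1(z)\varphi_1^{-1}$ and $\psi_2=P\varphi_2^{-1}$. We have $\|D\psi_i\|\le2$ on the corresponding balls, whose radii we call $\rho_i$. So $P\psi_1P^{-1}\psi_2$ is defined on the ball of radius $\min(\rho_2,\rho_1/2\Lambda)$, and its second derivative is at most $4\Lambda^3/\rho_1+2\Lambda^2/\rho_2$. Note that $D\varphi_1$ does not appear in \eqref{e.comp}.

Fix a very small $\eta>0$ and a finite $\eta$-dense subset $\mathcal N$ of $\{P\in SL(d,\RR):\sz P\le\sigma\}$. For each reference point and each $P'\in\mathcal N$, fix a map $h_{P'}$ given by $(*)$.

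The \emph{stations} of $\varphi$ are the maximal open dyadic cubes $Q$ whose closure contains a point $\varphi(z_0)$ with $\diam Q\le\eta\rho(\varphi,z_0)$. They are disjoint and fill the image of $\varphi$ up to a null set. By maximality, the side $\ell$ of $Q$ satisfies
\begin{equation}\label{e.side}
\log(1/\ell)\le\kappa(\varphi,z)+C\qquad\text{for all }z\in\varphi^{-1}(Q).
\end{equation}
Put $P=D\varphi(z_0)$. On $Q$, the matrix $P\,D(\varphi^{-1})$ is $\eta$-close to $I$. We define a map $h$ of $Q$ and two disjoint open \emph{pieces} $Q^+,Q^-$, as follows. The maps $h_{P'}$ are rescaled to $Q$.

\medskip\noindent\emph{Case $\sz P>\sigma$.} The matrix $P_*=(PP^T)^{-\sigma/(2\sz P)}$ satisfies $\sz{P_*}=\sigma$ and $\sz{P_*P}=\sz P-\sigma$. Choose $P'\in\mathcal N$ within $\eta$ of $P_*$. Put $h=h_{P'}$, $Q^-=Q$ and $Q^+=\emptyset$. If $\eta$ is small enough, then $\sz{D(h\varphi)}\le\sz{D\varphi}-\sigma+1$ on a proportion at least $1-p$ of $\varphi^{-1}(Q)$.

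\medskip\noindent\emph{Case $\sz P\le\sigma$.} Choose $P'\in\mathcal N$ within $\eta$ of $P^{-1}$. Choose a vector $v$ such that $\psi=P'^{-1}\varphi^{-1}+v$ moves $\varphi(z_0)$ by less than $\eta\ell$. If $\eta$ is small enough, pasting gives an $\eps$-small map $k'$ supported in $Q$ and equal to $\psi$ on its $p$-core. Put $h=h_{P'}\circ k'$. Let $Q^+$ be the set of interior points of the core that $k'$ sends into the interior of one of the cubes where $h_{P'}$ is affine. It fills a proportion at least $1-2p$ of $Q$. On $\varphi^{-1}(Q^+)$ the map $h\circ\varphi$ is locally a translation.

These translations differ from one another by $\ell$ times one of finitely many dyadic vectors. Since $v$ can vary in a ball of radius $\eta\ell$, we can choose it so that they are all dyadic, with denominators at most $C/\ell$.

\medskip
Let $\Sigma_Q$ be $\partial Q$ in the first case. In the second case, let it be the union of $\partial Q$, the boundary of the core, and the $k'$-preimages of the boundaries of the cubes of $h_{P'}$; we then put $Q^-=Q\setminus(Q^+\cup\Sigma_Q)$. There are finitely many maps $h_{P'}$. By Lemma~\ref{l.paste}, the following therefore hold uniformly in $\varphi$ and $Q$:
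\begin{itemize}
\item $\sz{Dh}\le C_0\tau$, and the support of $h$ is at distance at least $\ell/C$ from $\partial Q$;
\item $\|D^2h(y)\|\le C/d(y,\Sigma_Q)$, so that on each piece
\begin{equation}\label{e.kh}
\kappa(h,y)\le\log(1/\ell)+\xi(y)+C,\qquad\text{where }\xi(y)=\log^+\frac{\ell}{d(y,\Sigma_Q)};
\end{equation}
\item the mean of $\xi$ on $Q$ is at most $C$.
\end{itemize}

\subsection{The order of the corrections}

We have to decide which map $\varphi$ is corrected at each point of $W$. The \emph{return letters} $\sg$ and $\sfb$ stand for the restrictions of $F$ to $W_g$ and $W_b$. The \emph{station letters} $Q^\pm$ stand for the restrictions of $h$ to the pieces of a station $Q$. A \emph{word} is a finite sequence in which the two kinds of letters alternate, starting with a return letter. We identify it with the composition of its letters, applied from left to right, and we discard it if its domain is empty. Three classes of words are defined by induction on the length:
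\begin{itemize}
\item $\sfb$ is \emph{pending}; if $\varphi$ is pending, $Q$ is a station of $\varphi$ and $w$ is a block, then $\varphi\,Q^-w$ is pending;
\item if $\varphi$ is pending and $Q$ is a station of $\varphi$, then $\varphi\,Q^+$ is \emph{settled};
\item $\sg$ is a \emph{block}; a settled word followed by a block is a block.
\end{itemize}
Settled words are locally translations. Hence blocks are locally affine, with derivative $\Delta$. From now on, a station means a station of a pending word.

One can think of $\sfb$ and $Q^+$ as opening and closing parentheses. Give them the weights $1$ and $-1$, and give the other letters weight $0$. By induction, a pending word has weight $1$ and its non-empty prefixes have weight at least $1$. A block has weight $0$ and its prefixes have weight at least $0$; its proper prefixes that end with a return letter have weight at least $1$. It follows that \emph{a pending word is neither a proper suffix of a pending word nor a suffix of a block}.

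\begin{lemm}\label{l.disjoint}
The stations are pairwise disjoint. If two words end with return letters and their images meet, then one is a suffix of the other.
\end{lemm}
\begin{proof}
Suppose that the stations of the pending words of length less than $a$ are disjoint. The second assertion then holds for words that use only these stations. Indeed $F$ is injective and $h$ is a bijection of each station, so the letters can be read backwards from a common point of the images. Pending words of length at most $a$ use only these stations, and none is a proper suffix of another. So their images are disjoint, and so are their stations.
\end{proof}

Let $\Omega$ be the complement of the stations in $W$, and extend $h$ by the identity on $\Omega$. Then $T=F\circ h$ is a measure-preserving bijection of $W$, modulo null sets. Let $\Phi$ be its first return map to $\Omega$.

\begin{lemm}\label{l.return}
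Almost every $y\in\Omega$ lies in the domain of a unique block, and this block sends $y$ to $\Phi(y)$.
\end{lemm}
\begin{proof}
Read the letters along the orbit of $y$, pausing after each return letter. By induction on the rules above, if the weight is positive then the suffix that starts at the last unclosed $\sfb$ is pending. In that case the current point almost surely lies in a piece of a station of this suffix, and the reading continues. At the first pause where the weight is zero, the word read is a block. Such a pause occurs by Poincar\'e recurrence, since otherwise the orbit would never return to $\Omega$. The end point is not in a station: by Lemma~\ref{l.disjoint} the block would be a proper suffix of a pending word, and $y$ would be in a station. Uniqueness holds because the letters are determined by $y$ and a block must end at that pause.
\end{proof}

\subsection{Measure of the domain and size of the pieces}

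\begin{lemm}\label{l.measure}
We have $Hm(\Omega)>1-\delta$.
\end{lemm}
\begin{proof}
Give $\sfb$ rank $1$, and give $\varphi\,Q^-w$ the rank of $\varphi$ plus one. The rank is the number of prefixes of weight $1$ that end with a return letter. So pending words of the same rank $i$ have disjoint domains. Let $D_i\subset W_b$ be the union of these domains. The total measure of the stations is $\sum_im(D_i)$.

Put $v_i=\sigma+\sz{D\varphi}$ on the domain of each pending word $\varphi$ of rank $i$, and $v_i=0$ outside $D_i$. Consider a station $Q$ of such a word. At a point of $\varphi^{-1}(Q)\cap D_{i+1}$, the word of rank $i+1$ has derivative $\Delta\,Dh\,D\varphi$. So $v_{i+1}\le v_i+2C_0\tau$ on $\varphi^{-1}(Q)$, if $\tau$ is large. On a proportion at least $1-2p$ of this set we have $v_{i+1}\le v_i-\frac34\sigma$: in the first case of Section~\ref{ss.station} the derivative has decreased, and in the second case $v_{i+1}=0$ on $\varphi^{-1}(Q^+)$. By \eqref{e.p},
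$$\int v_{i+1}\,dm\le\int v_i\,dm-\frac\sigma2m(D_i).$$
Since $v_1\le\sigma+C_0R$ on $W_b$, the bounds \eqref{e.bad} give
$$\sum_im(D_i)\le\frac2\sigma\int v_1\,dm\le\Big(2+\frac{2C_0(L+2)}c\Big)\frac\beta H.$$
We conclude with $Hm(W)>1-\beta$ and \eqref{e.p}.
\end{proof}

In what follows, points of $\Omega$ are taken in a $\Phi$-invariant subset of full measure on which Lemma~\ref{l.return} holds and which avoids the dyadic hyperplanes.

\begin{lemm}\label{l.size}
There is an integrable function $n\colon\Omega\to\mathbb N$ with the following properties. Let $y\in\Omega$, let $w$ be its block, and write $n=n(y)$.
\begin{enumerate}
\item The domain of $w$ contains $B(y,2^{-n})$ and its image contains $B(\Phi y,2^{-n})$. On these balls, $w$ and $w^{-1}$ are $z\mapsto\Delta z+b$ and its inverse, with $b\in2^{-n}\ZZ^d$.
\item The supports of $h$ in the stations occurring in $w$ are at distance more than $2^{-n}$ from $\Omega$. So are the points at which station letters are applied when $w$ is applied to a point of $B(y,2^{-n})$.
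\item If $y'\in\Omega$ and $|\Phi y-\Phi y'|<2^{-\max(n(y),n(y'))}$, then $\Phi y-\Phi y'=\Delta(y-y')$.
\end{enumerate}
\end{lemm}
\begin{proof}
Define the \emph{cost} of a station letter at $z$ to be $C+\xi(z)$, and that of a return letter to be
$$CR(z)+\sum_{t=0}^{R(z)}\log^+\frac1{d(g_1^tz,\partial W)},$$
with $C$ large. Both are integrable on $W$, the second by Kac's formula. The cost of a word at a point is the sum of the costs of its letters along the trajectory. By Kac's formula again, the cost of the block of $y$ is an integrable function of $y\in\Omega$.

We claim that $\kappa$ is at most the cost, for words of all three classes. For return letters this holds because the first two derivatives of $g_1^{\pm t}$ grow at most exponentially in $t$. When a station letter is appended to a pending word, $\kappa$ increases by at most $\xi$ plus a constant, by \eqref{e.comp}, \eqref{e.side} and \eqref{e.kh}. When a block is appended to a word, \eqref{e.comp} bounds $\kappa$ by the larger of the two costs plus $3\sz\Delta+2$, hence by their sum. This proves the claim.

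Let $n(y)$ be a large fixed multiple of the cost of $w$ at $y$, rounded up. The claim gives the two balls in item 1. With \eqref{e.side}, it bounds $\log(1/\ell)$ for each station occurring in $w$, and hence the denominator of $b$. It also bounds the logarithm of the inverse distance from $\partial Q$ to the support of $h$, and to the point of $Q$ on the trajectory of $y$. Return times are locally constant, so the prefixes of $w$ have Lipschitz constants at most exponential in the cost on $B(y,2^{-n})$. This gives item 2.

For item 3, the images of the two blocks both contain $\Phi y$ and $\Phi y'$. So one block is a suffix of the other. If the block of $y$ were a proper suffix of that of $y'$, then $y$ would be in a station, and symmetrically. Hence the blocks are equal, and item 1 applies.
\end{proof}

\section{Closing most orbits: proof of Proposition~\ref{p.main}}\label{s.close}
\subsection{A finite graph}

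For a large integer $N$ put $\Omega_N=\{n\le N\}$. Since $n$ is integrable,
\begin{equation}\label{e.leak}
N\,m(\Omega\setminus\Omega_N)\longrightarrow0.
\end{equation}
Call \emph{cells} the dyadic cubes of side $2^{-2N}$; their diameter is less than $2^{-N}$. They are the vertices of an oriented graph. Its edges are those bricks of cells that meet $\Omega_N$. By Lemma~\ref{l.size}, such a brick lies in the domain of a single block, which maps it affinely onto a plate of some cell. The edge goes from the cell that contains the brick to the cell that contains this plate. By item 3 of the same lemma, distinct edges have distinct plates.

A set of edges is \emph{balanced} if each vertex has as many incoming as outgoing edges in the set. Its \emph{volume} is the total volume of its bricks.

\subsection{Existence of a large balanced set}

\begin{prop}\label{p.balanced}
As $N\to\infty$, there are balanced sets of volume at least $m(\Omega)-o(1)$.
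\end{prop}
\begin{proof}
The largest volume of a balanced set is the maximum of $\sum_em(e)x_e$ over all $x_e\in[0,1]$ that satisfy conservation at each vertex, since network flow problems have integral solutions. By linear programming duality it equals
$$\min_u\sum_em(e)\big(1+u(\text{end of }e)-u(\text{origin of }e)\big)^+,$$
where $u$ ranges over real functions on the cells. Fix a minimizer $u$, viewed as a step function. Put $w=(1+u\circ\Phi-u)^+$ on $\Omega_N$ and $w=0$ elsewhere. The minimum is at least $\int w$. So it suffices to prove $\int w\ge m(\Omega)-o(1)$, and we may assume $\int w\le m(\Omega)$.

Write $S_tw$ for the Birkhoff sums of $w$ under $\Phi$. If $y,\dots,\Phi^{t-1}y\in\Omega_N$, then
\begin{equation}\label{e.sum}
S_tw(y)\ge t+u(\Phi^ty)-u(y).
\end{equation}

\medskip\noindent\emph{Product structure.} Fix $\theta>0$. Since $n$ is integrable, $n(\Phi^ty)=o(|t|)$ almost everywhere. So, for some $\ell$, the set
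$$\Lambda=\{y\in\Omega:\ n(\Phi^ty)\le\ell+|t|/2\ \text{ for all }t\in\ZZ\}$$
has measure larger than $(1-\theta)m(\Omega)$. By the density theorem there are disjoint cubes $C_1,\dots,C_I$, of diameter less than $2^{-\ell-1}$ and total measure larger than $(1-\theta)m(\Omega)$, in each of which $\Lambda$ has density larger than $1-\theta$. They do not depend on $N$.

For $x,y\in C_i$ put $z=(y_1,x_2,\dots,x_d)$. If $x,y,z\in\Lambda$, induction with items 1 and 3 of Lemma~\ref{l.size} gives
\begin{equation}\label{e.hopf}
|\Phi^tz-\Phi^ty|<2^{-t-\ell-1},\qquad|\Phi^{-t}z-\Phi^{-t}x|<2^{-t-\ell-1}\qquad(t\ge0).
\end{equation}

\medskip\noindent\emph{Comparing the past and the future.} Choose $x,y$ independently and uniformly in $C_i$. Then $z$ is uniform too. For a constant $a$ independent of $N$, and for all large $N$, the following hold together with probability at least $1-4\theta$:
\begin{itemize}
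\item $x,y,z\in\Lambda$;
\item $\Phi^tz\in\Omega_N$ for $|t|\le3N$, by \eqref{e.leak};
\item $\Phi^{-3N}x$ and $\Phi^{3N}y$ are at distance more than $2^{-3N}$ from the boundaries of the cells;
\item $S_{6N}w(\Phi^{-3N}z)\le aN$, by Markov's inequality.
\end{itemize}
For such pairs, \eqref{e.hopf} and \eqref{e.sum} give
$$u(\Phi^{3N}y)-u(\Phi^{-3N}x)=u(\Phi^{3N}z)-u(\Phi^{-3N}z)\le aN.$$
Let $u_i$ be the smallest number such that the points $x\in C_i\cap\Omega$ with $u(\Phi^{-3N}x)\le u_i$ fill a proportion at least $\sqrt\theta$ of $C_i$. By independence, the points $y$ with $u(\Phi^{3N}y)>u_i+aN$ fill a proportion at most $4\sqrt\theta$. Hence the set
$$\Gamma_i=\{y\in C_i\cap\Omega:\ u(\Phi^{-3N}y)\ge u_i,\ \ u(\Phi^{3N}y)\le u_i+aN\}$$
has density at least $1-6\sqrt\theta$ in $C_i$.

Suppose that $y$ and $\Phi^ty$ are in the same $\Gamma_i$ and that the orbit between them stays in $\Omega_N$. Then
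\begin{equation}\label{e.loop}
S_tw(y)\ge t-(6+a)N.
\end{equation}
This is trivial for $t\le6N$. Otherwise it follows from \eqref{e.sum}, applied between the times $3N$ and $t-3N$.

\medskip\noindent\emph{Long orbits.} Put $\Gamma=\bigcup\Gamma_i$ and fix an integer $j$. Consider an orbit segment of length $jN$ contained in $\Omega_N$. Take the interval from its first visit to $\Gamma$ to its last visit to the same $\Gamma_i$. Start again at the next visit to $\Gamma$, and so on. We obtain at most $I$ disjoint intervals, which contain all the visits to $\Gamma$. By \eqref{e.loop},
$$S_{jN}w\ge S_{jN}\mathbf 1_\Gamma-I(7+a)N.$$
By \eqref{e.leak}, this holds outside a set of measure $o(1)$. Integrating and dividing by $jN$, we get
$$\int w\ge(1-6\sqrt\theta)(1-\theta)m(\Omega)-\frac{I(7+a)}j\,m(\Omega)-o(1).$$
Let $N\to\infty$, then $j\to\infty$, then $\theta\to0$.
\end{proof}

\subsection{End of the proof of Proposition~\ref{p.main}}

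By Lemma~\ref{l.measure} and Proposition~\ref{p.balanced}, for large $N$ there is a balanced set of volume larger than $(1-\delta)/H$. Call its bricks, and their plates, \emph{selected}. In each cell that contains a selected brick, choose a bijection from plates to bricks that matches the selected ones. Realize it on the $\delta$-cores as at the beginning of Section~\ref{s.affine}. These cells lie in $W$ by Lemma~\ref{l.size}. We obtain a product $k$ of $L$ maps that are $\eps$-small.

Let $h_N$ be equal to $h$ on the finitely many stations that occur in the blocks of selected bricks, and to the identity elsewhere. It is smooth. By Lemma~\ref{l.tower}, the map $F\circ h_N\circ k$ is the first return map to $W$ of a smooth $g\in\cU$.

Follow the core of a selected plate. The map $k$ sends it onto the core of a selected brick, with derivative $\Delta^{-1}$. Every cell on which $k$ acts meets $\Omega$ and has diameter less than $2^{-N}$. So, by item 2 of Lemma~\ref{l.size}, the map $h_N$ is the identity on this brick, and the intermediate points of its block avoid all these cells. The orbit therefore follows the block, and arrives on the core of a selected plate. The total map is a translation near the core.

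Thus the cores of the selected plates are permuted by translations, and each cycle of the permutation is a periodic tower. Since return times to $W$ are at least $H$, these towers have total measure larger than $(1-\delta)^2>1-3\delta$.\qed

\section{From large to full measure: proof of Theorem~\ref{t.main}}\label{s.full}

We return to the normalization $m(M)=1$. An orbit along which $Dg^q=I$ has no dominated splitting, and domination is open. So the second assertion of Theorem~\ref{t.main} implies the first.

\subsection{Periodic towers of large measure}

\begin{lemm}\label{l.zero}
If $f$ is not dominated, it is a limit of diffeomorphisms for which almost every point is non-periodic and has only zero exponents.
\end{lemm}
\begin{proof}
By \cite[Th\'eor\`eme 1.4]{BC}, a small perturbation of $f$ has a periodic point whose derivative at the period $q$ is the identity. Take a small cube around this point. Approximate the map by a smooth conservative one \cite{Av}, and paste the inverse of its $q$-th iterate on the cube. This creates an open set of periodic points.

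Pasting linear maps, we can now create, for each $1\le i<d$, a periodic orbit with simple eigenvalues whose $i$-th and $(i+1)$-th eigenvalues, ordered by modulus, are non-real and conjugate, the others having different moduli. These orbits persist, and they prevent domination on an open set. A generic element of this open set has zero exponents by \cite[Theorem B]{ACW}, and countably many periodic points by \cite{Ro}.
\end{proof}

With Proposition~\ref{p.main} for $X=M$ and the density of smooth maps \cite{Av}, we obtain:

\begin{coro}\label{c.large}
If $f$ is not dominated and $\delta>0$, then $f$ is a limit of smooth diffeomorphisms having finitely many disjoint periodic towers of total measure larger than $1-\delta$.
\end{coro}

\subsection{Perturbing outside the towers}\label{ss.relative}

Let $g$ be smooth, and let $Z$ be a non-empty finite union of disjoint periodic towers of $g$. Put $X=M\setminus Z$. Let $\cX_0$ be the set of smooth conservative diffeomorphisms that agree with $g$ near $Z$. Its $C^1$-closure $\cX$ is a Baire space, and its elements preserve $X$.

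\begin{rema}\label{r.back}
Suppose that $f\in\diff$ agrees with $g$ on a union $Z^+$ of slightly larger periodic towers. Any smooth $f'$ close enough to $f$ can be modified inside $Z^+$ into an element of $\cX_0$ close to $f$: it suffices to paste $f'^{-1}\circ g$ on each level. In particular $f\in\cX$, by \cite{Av}.
\end{rema}

We use the main perturbation of Bochi and Viana. Let $\lambda_1\ge\dots\ge\lambda_d$ be the Lyapunov exponents, and put $\mathcal L_i(f)=\int(\lambda_1+\dots+\lambda_i)\,dm$. This function is upper semicontinuous.

\begin{theo}[{\cite[Section 4]{BV}}]\label{t.bv}
Suppose that almost no orbit of $f\in\diff$ has a dominated splitting. For $1\le i<d$ and $\eta>0$, there is $\tilde f\in\diff$ arbitrarily close to $f$ with
$$\mathcal L_i(\tilde f)<\mathcal L_i(f)-\tfrac12\int(\lambda_i-\lambda_{i+1})\,dm+\eta.$$
\end{theo}

Their perturbation is made in finitely many arbitrarily thin tubes around finite orbit segments of points where $\lambda_i>\lambda_{i+1}$. For $f\in\cX$ these points lie in $X$. So we may take $\tilde f=f\circ k$, with $k$ a $C^1$ diffeomorphism compactly supported in $X$. Approximating $f$ by elements of $\cX_0$ and using Remark~\ref{r.back}, we see that $\tilde f\in\cX$.

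\begin{lemm}\label{l.relative}
For generic $f\in\cX$, almost every point of $X$ is non-periodic and has only zero exponents.
\end{lemm}
\begin{proof}
Let $D_\ell(f)$ be the set of points whose orbit has an $\ell$-dominated splitting. The compact sets $D_\ell(f)$ and $\operatorname{Fix}(f^\ell)$ vary upper semicontinuously with $f$. So the function
$$\mu_\ell(f)=m(D_\ell(f))+m(\operatorname{Fix}(f^\ell)\setminus Z)$$
is upper semicontinuous. We show that it takes arbitrarily small values near any $f\in\cX_0$.

Choose $Z^+$ as in Remark~\ref{r.back}, with $\ell\,m(Z^+\setminus Z)$ small. The map $f$ is not dominated. By Lemma~\ref{l.zero}, semicontinuity and \cite{Av}, there is a smooth $f'$ arbitrarily close to $f$ for which $D_\ell(f')$ and $\operatorname{Fix}(f'^\ell)$ have arbitrarily small measure. Modify it inside $Z^+$ to get $f''\in\cX_0$. Since $D_\ell(f)$ is disjoint from $Z^+$, so is $D_\ell(f'')$. Hence $D_\ell(f'')\subset D_\ell(f')$. A periodic orbit of $f''$ outside $Z$ either meets $Z^+\setminus Z$ or is an orbit of $f'$. So $\mu_\ell(f'')$ is small.

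It follows that all the $\mu_\ell$ vanish at a generic $f\in\cX$. We may also assume that $f$ is a continuity point of each $\mathcal L_i$ restricted to $\cX$. Theorem~\ref{t.bv} then forces $\lambda_i=\lambda_{i+1}$ almost everywhere, for all $i$. The sum of the exponents is zero, so they all vanish.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t.main}}

Start from a pair $(g_1,Z_1)$ given by Corollary~\ref{c.large}. Given $(g_j,Z_j)$, form the space $\cX$. Apply Proposition~\ref{p.main} to a generic $f\in\cX$ close to $g_j$, with $f'\in\cX_0$. We get a smooth $g_{j+1}$, arbitrarily close to $g_j$ and equal to it near $Z_j$. It has a finite union of disjoint periodic towers $Z_{j+1}\supset Z_j$ with $m(M\setminus Z_{j+1})\le\frac12m(M\setminus Z_j)$.

If the successive distances decrease fast enough, the $g_j$ converge in $\diff$ to a diffeomorphism in the prescribed neighbourhood. It agrees with $g_j$ on $Z_j$. So every point of the open set $\bigcup_j\inte Z_j$, which has full measure, is periodic.\qed

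\section{Cyclic approximation: proof of Theorem~\ref{t.cyclic}}\label{s.cyclic}
\subsection{A connecting lemma outside an invariant set}\label{ss.connect}

We use the perturbation boxes of \cite[Section 2]{BC}, associated with a smooth map $g$ and a $C^1$-neighbourhood of it. These are small open cubes divided into closed \emph{tiles}. The \emph{support} of such a box is the disjoint union of a fixed number of its iterates. We need two facts.

\begin{itemize}
\item[(a)] Consider finitely many boxes with disjoint supports, and a pseudo-orbit whose ends lie outside the supports. Suppose that each of its jumps goes from a point $z$ to $g(z')$, with $z,z'$ in one tile. Then a smooth conservative perturbation inside the supports, in the given neighbourhood, has a true orbit with the same ends \cite[Lemme 2.3, Remarque 2.5, Th\'eor\`eme 6.1]{BC}.
\item[(b)] Let $\Gamma$ be a compact set without periodic points, contained in an invariant open set. There are finitely many boxes with disjoint supports, relatively compact in this open set, such that every point of $\Gamma$ has an iterate in the interior of a tile.
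\end{itemize}

Fact (b) is stated in \cite[Corollaire 4.1]{BC} for invariant compact sets, but its proof does not use invariance. Indeed, apply \cite[Lemme 3.6]{BC} successively to small balls covering $\Gamma$. This gives an open set $U$ with small components, disjoint from as many of its iterates as we wish, and contained in a small neighbourhood of finitely many iterates of $\Gamma$. It also gives a compact set $V\subset U$ that meets the orbit of every point of $\Gamma$. The proof of the corollary builds the boxes from such a pair $(U,V)$ alone.

\begin{lemm}\label{l.connect}
Let $g$ be smooth and conservative, and let $Z$ be an invariant compact set with connected complement. Let $x,y\notin Z$ be such that the $\alpha$-limit set of $x$ and the $\omega$-limit set of $y$ lie in $Z$. Then some arbitrarily $C^1$-small perturbation of $g$, equal to $g$ near $Z$, has an orbit containing $g^{-t}x$ and $g^ty$ for all large $t$.
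\end{lemm}
\begin{proof}
Let $O$ be a connected open set that contains $x,y$ and is relatively compact in $M\setminus Z$. The transversality argument of \cite{Ro} only requires perturbations near one point of each periodic orbit. So it gives a small perturbation, equal to $g$ outside $O$, with countably many periodic points in $O$. The far past of $x$ and the far future of $y$ are unchanged, and their new orbits still meet $O$. Join these two orbits by an arc $\Gamma\subset O$ without periodic points, and apply (b) in $M\setminus Z$.

The orbits of the interiors of the tiles are open sets that cover $\Gamma$. If two of them meet, Poincar\'e recurrence gives a forward orbit segment from either tile to the other. Since $\Gamma$ is connected, there is a pseudo-orbit as in (a) from a far negative iterate of $x$ to a far positive iterate of $y$. Apply (a).
\end{proof}

\subsection{Preparation of the towers}

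By Corollary~\ref{c.large}, we may start from a smooth $g$ with periodic towers, indexed by $i\in\ZZ/I\ZZ$, of total measure close to $1$. Each step below loses an arbitrarily small part of this measure.

\medskip\noindent\emph{Longer periods.} As in the Anosov--Katok method \cite{AK}, we first add a small rational rotation. By Moser's theorem, most of the base of each tower is filled by a conservatively embedded copy of $\TT\times B$, where $B$ is a cube of $\RR^{d-1}$. Compose $g$ with the time $1/j$ map of a divergence-free field, supported in the base, that generates the rotations of $\TT$ near $\TT\times B$. The product $U_i$ of $B$ with an interval slightly shorter than $1/j$ is then the base of a periodic tower. In the coordinates of $\TT\times B$, $j$ of its levels are translates of $U_i$.

So there is $\eps>0$, independent of $j$, such that we may compose the return map on $U_i$ with any $j$ maps that are $\eps$-small and supported in $U_i$, without leaving the prescribed neighbourhood. We call these maps \emph{layers}. The number of layers used below depends only on $d$, $\eps$ and the relative volume of the cores. We fix $j$ larger than this number.

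\medskip\noindent\emph{Entrances and exits.} Choose a closed box $Z_i\subset\inte U_i$ that fills most of $U_i$. Choose a line $\ell_i$, parallel to the first axis, that crosses $\inte Z_i$ close to the face where $y_2$ is minimal. Translate the coordinates so that $\ell_i$ is the first axis. Take two small open balls in $U_i\setminus Z_i$, centred on $\ell_i$ and tangent to $Z_i$ on opposite sides. Let $\chi$ be smooth, positive and radially decreasing in these balls, and zero elsewhere. The field
$$\big(\partial_2(y_2\chi),-\partial_1(y_2\chi),0,\dots,0\big)$$
is divergence free and equals $\chi e_1$ on $\ell_i$. Put a very short time map $\phi$ of this field in the second layer. It is the identity on $Z_i$. On $\ell_i$, the orbits in one ball converge to $\partial Z_i$ in the future, and those in the other ball converge to $\partial Z_i$ in the past. We call them \emph{incoming} and \emph{outgoing}.

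\medskip\noindent\emph{Connections.} Let $Z$ be the union of the towers over the $Z_i$. For each $i$ in turn, use Lemma~\ref{l.connect} to join an outgoing orbit of $Z_i$ to an incoming orbit of $Z_{i+1}$, and then add this connecting orbit to $Z$. The set $Z$ remains compact, with connected complement. The dynamics near the towers is unchanged.

On the $i$-th connecting orbit, choose $a_i\in\ell_i$ far in the past and $a'_{i+1}\in\ell_{i+1}$ far in the future. Along an incoming orbit $D\phi$ tends to $I$. So, by pasting linear maps close to $I$ in tiny neighbourhoods of finitely many of its points, and moving $a'_{i+1}$ beyond them, we can arrange that the \emph{transition} from $a_i$ to $a'_{i+1}$ has derivative $I$ at $a_i$. Near the segment $[a'_i,a_i]\subset\ell_i$, the return map is still $\phi$.

\subsection{Merging the cycles}

Let $\rho$ be very small and put $\lambda=10\sqrt d$. In $[a'_i,a_i]$, follow the forward $\phi$-orbit of $a'_i$ and the backward orbit of $a_i$ as long as their steps are at least $\lambda\rho$. On the remaining segment $\phi$ moves points by at most $2\lambda\rho$, by the monotonicity of $\chi$. Divide this segment into intervals of length between $\lambda\rho$ and $2\lambda\rho$. We get points $a'_i=z_0<\dots<z_J=a_i$ with
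$$|z_{s+1}-z_s|\ge\lambda\rho,\qquad|\phi(z_s)-z_{s+1}|\le2\lambda\rho.$$
Let $c_s$ be the cube of side $\rho$ centred at $z_s$.

In the first layer, paste on the disjoint cubes of side $3\rho$ with the same centres. We can thus make $\phi$ a translation near $c_s$ for $s<J$, and make the transition a translation near $c_J$. In the layers that follow $\phi$, slide the cubes simultaneously from $\phi(z_s)$ to $z_{s+1}$, at constant speeds. Their centres stay at least $\lambda\rho/2$ apart and travel at most $2\lambda\rho$. So pasting small translations achieves this in a number of layers that depends only on $d$ and $\eps$.

As $\rho\to0$, the supports of the slidings accumulate only on $Z_i$. Those of the first layer accumulate only on $Z_i$ and on the two half-orbits. So, for small $\rho$, they avoid the finitely many intermediate points of the transitions. The cubes $c_s$, for all $s$ and all $i$, now form a single cycle and are permuted by translations.

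In each $Z_i$, take the grid of side $\rho$ that contains one cube $c_*$ of this cycle, chosen near the middle of $\ell_i\cap Z_i$. Consider the grid cubes contained in $Z_i$ whose centres satisfy $y_2\ge3\rho$. They form a box that fills most of $Z_i$, and so far they are fixed by the return map. Choose a spanning tree of their adjacency graph. Add an edge from $c_*$ to the grid cube at distance $3\rho$ above it.

For each of these edges, exchange the cores of its two cubes by translations, using Lemma~\ref{l.move} in the smallest box that contains both. The edges split into $2d+1$ families, in each of which these boxes have disjoint interiors. Up to rescaling there are finitely many such exchanges. So the number of layers needed is again bounded.

Each exchange merges two distinct cycles. Therefore all the cores now form a single cycle, and its return map is a translation preserving a core, that is, the identity. This is a periodic tower of measure as close to $1$ as we wish. Each level is the image of a cube of side less than $\rho$ under a number of iterates bounded independently of $\rho$. Hence the diameters of the levels tend to $0$ with $\rho$. This proves Theorem~\ref{t.cyclic}.\qed

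\subsection{Proof of Corollary~\ref{c.generic}: the genericity argument}

Let $\cO_j$ be the set of $f\in\diff$ for which there are a compact set $D$ and an integer $q$ such that:
\begin{itemize}
\item $D,\dots,f^{q-1}(D)$ are disjoint, have diameters less than $1/j$, and have total measure larger than $1-1/j$;
\item $d(f^qx,x)<1/j$ on their union.
\end{itemize}
This set is open. By Theorem~\ref{t.cyclic}, its union with the open set of dominated diffeomorphisms is dense. The intersection of these unions is residual, and its non-dominated elements belong to every $\cO_j$.

For such an $f$, the corresponding heights $q_j$ tend to infinity and $f^{q_j}\to\id$ in measure. So $f$ is rigid. Any measurable set lies between a compact set and an open set of nearly the same measure, and for large $j$ it is approximated by the union of the levels that meet this compact set. So $f$ has rank one. Rank one implies simple spectrum (see \cite{Fe}). Rigidity excludes mixing and, by the Riemann--Lebesgue lemma, any absolutely continuous part in the spectrum.\qed

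\appendix
\section{The pasting lemma}

Conservative pasting lemmas are usually derived from the theorem of Dacorogna and Moser \cite{DM}, which requires smallness in a norm stronger than $C^1$; see \cite{AM,Te}. For Lemma~\ref{l.paste} we borrow two ideas from Avila \cite{Av}. We work on a Whitney decomposition, and we use the given conservative map to decide how much mass neighbouring cubes must exchange.

\medskip\noindent\emph{A non-conservative extension.} Put $v=\psi-\id$, and fix a cube $Q'$ strictly between $Q_0$ and $Q_1$. Let $(\chi_j)$ be a Whitney partition of unity on $\RR^d\setminus Q_0$. Thus $\chi_j$ is supported in a cube whose side $r_j$ is comparable to a small fixed multiple of its distance to $Q_0$. The cubes have bounded overlap, and $\|D^a\chi_j\|\le Cr_j^{-a}$ for $a\le3$. Add together the functions whose cubes are not contained in $Q'$. Call the sum $\chi_0$, and put $r_0=1$.

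We may assume $\eta>0$. Choose a small $r_*$ such that $r_*^{a-1}\|D^av\|\le\eta$ for $a=2,3$. Put $v_0=0$. For $j\ne0$, let $v_j$ be $v$ if $r_j\le r_*$, and the value of $v$ at the centre of the $j$-th cube otherwise. The function $\tilde v=\sum\chi_jv_j$, extended by $v$ on $Q_0$, is smooth. It equals $v$ near $Q_0$ and vanishes outside $Q'$. On the part of the support of $\chi_j$ that lies in $Q_1$,
$$|\tilde v-v|\le C\eta r_j,\qquad\|D^a\tilde v\|\le C\eta r_j^{1-a}\quad(1\le a\le3).$$
So $\tilde\psi=\id+\tilde v$ is a diffeomorphism if $\eta_0$ is small. Its Jacobian $J$ satisfies $\int(J-1)=0$ and $\|D^a(J-1)\|\le C\eta r_j^{-a}$ for $a\le2$.

\medskip\noindent\emph{Localizing the error.} Put $\psi_t=\psi+t(\tilde v-v)$. Since $\det D\psi=1$, Piola's identity gives $J-1=\dv w$ on $Q_1$, where
$$w=\int_0^1\operatorname{adj}(D\psi_t)(\tilde v-v)\,dt.$$
The field $w$ vanishes near $Q_0$, and $|w|\le C\eta r_j$ on the support of $\chi_j$. Define
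$$m_{ij}=\int w\cdot(\chi_i\nabla\chi_j-\chi_j\nabla\chi_i).$$
These numbers are antisymmetric, only finitely many are non-zero, and $|m_{ij}|\le C\eta r_j^d$. For $j\ne0$,
$$\sum_im_{ij}=\int w\cdot\nabla\chi_j=-\int\chi_j(J-1).$$
For each pair of overlapping supports, choose a standard bump function $b_{ij}=b_{ji}$ of integral $1$, at scale $\min(r_i,r_j)$ around a point of the overlap. Put
$$e_j=\chi_j(J-1)+\sum_im_{ij}b_{ij}.$$
Then $\sum e_j=J-1$ and $\|D^ae_j\|\le C\eta r_j^{-a}$ for $a\le2$. Each $e_j$ with $j\ne0$ has integral zero, and therefore so does $e_0$.

For $j\ne0$, successive integration in the coordinates solves $\dv X_j=e_j$, with $X_j$ supported in a fixed multiple of the $j$-th cube and $\|D^aX_j\|\le C\eta r_j^{1-a}$ for $a\le2$. Since $\inte Q_1\setminus Q_0$ is connected, the same holds for $j=0$, with support in a fixed compact subset of it; see \cite{Mo}. Put $X=\sum X_j$, a finite sum.

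\medskip\noindent\emph{Moser's correction.} Let $\theta_t$ be the flow of the time-dependent field $Y_t=-X/(1+t(J-1))$. It pulls the density $1+t(J-1)$ back to $1$. So $k=\tilde\psi\circ\theta_1$ is conservative. It equals $\psi$ near $Q_0$ and is supported in a fixed compact subset of $\inte Q_1$. Writing $r=d(x,Q_0)$, we have
$$|Y_t|\le C\eta r,\qquad\|DY_t\|\le C\eta,\qquad\|D^2Y_t\|\le C\eta/r.$$
Thus $r$ changes by a bounded factor along trajectories. Gronwall's lemma gives $\|\theta_1-\id\|_{C^1}\le C\eta$ and $\|D^2\theta_1\|\le C\eta/r$. The estimates for $k$ follow.\qed

\end{document}
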